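\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\W}{{\textstyle\bigwedge}}
\newcommand{\vE}{\mathsf{E}}
\newcommand{\vF}{\mathsf{F}}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Higher structure maps and the formats with a Noetherian generic resolution}
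\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Fix the Betti numbers of a finite minimal free resolution. A resolution of this format is generic if it specializes to all the others. We determine, in characteristic zero and in every length, when a generic resolution exists over a Noetherian ring. In length three this happens exactly for the Dynkin formats, so in the other cases Weyman's ring has no Noetherian substitute. In length four it happens exactly for the formats $(f_0,3,5,t+3,t)$, and the only longer examples are $(f_0,3,5,7,5,1)$. The proof uses higher structure maps to deform an arbitrary resolution and to make an affine Weyl group act on graded Betti numbers.
\end{abstract}

\section{Introduction}

In his lectures \cite{H75}, Hochster proposed to study the finite free resolutions of a given size through one example from which all the others can be obtained. The model for this is the Hilbert--Burch theorem. By a \emph{resolution} we mean an acyclic complex of finite free modules with bases,
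\[
\FF:\ 0\longrightarrow F_n\xrightarrow{d_n}F_{n-1}\longrightarrow\cdots\longrightarrow F_1\xrightarrow{d_1}F_0 .
\]
Its \emph{format} is $f=(f_0,\dots,f_n)$, where $f_i$ is the rank of $F_i$. Write $f_i=r_i+r_{i+1}$ with $r_{n+1}=0$, so that $r_i$ is the rank of $d_i$ for $i\geq1$. A resolution $\GG$ of format $f$ over a ring $S$ is \emph{generic} if every resolution of format $f$ over a Noetherian ring $R$ equals $\GG\otimes_SR$ for some homomorphism $S\to R$.

Hochster constructed generic resolutions of length two over finitely generated rings. Bruns \cite{Br84} proved that generic resolutions exist in every length, but he obtains his rings by adjoining infinitely many variables. The following problem goes back to \cite{H75} and is raised again in the introductions of \cite{W18} and \cite{LW}.

\begin{problem}\label{problem}
Which formats have a generic resolution over a Noetherian ring?
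\end{problem}

The best previous result is due to Weyman \cite{W89,W18}. For each format of length three he constructed a particular generic ring $\hat R_{gen}$ over $\mathbb C$, and proved that it is Noetherian exactly when the graph $T_{r_1+1,\,r_2-1,\,r_3+1}$ is a Dynkin diagram. Generic rings are not unique, however, so this leaves open whether another choice could be Noetherian for the remaining formats. In length four and beyond no analogue of $\hat R_{gen}$ is available.

We call a format \emph{admissible} if $r_0\geq0$, $r_n\geq1$, and $r_i\geq i$ for $1\leq i<n$. By the syzygy theorem \cite{EG}, every minimal resolution over a Noetherian local ring containing a field has an admissible format. We solve Problem~\ref{problem} for all these formats.

\begin{thm}\label{main}
Let $f$ be an admissible format, and let all rings be $\mathbb C$-algebras. The following are equivalent.
\begin{enumerate}
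\item There is a generic resolution of format $f$ over a Noetherian ring.
\item Some resolution over a Noetherian ring specializes to every resolution of format $f$ over a local ring essentially of finite type.
\item One of the following holds:
\begin{itemize}
\item $n\leq2$;
\item $n=3$ and $\frac1{r_1+1}+\frac1{r_2-1}+\frac1{r_3+1}>1$;
\item $n=4$ and $f=(f_0,3,5,t+3,t)$ for some $t\geq1$;
\item $n=5$ and $f=(f_0,3,5,7,5,1)$.
\end{itemize}
\end{enumerate}
In the last two cases the generic ring can be taken to be a polynomial ring.
\end{thm}

Thus in length three the Dynkin condition is intrinsic to the format. In length four, even the format $(1,4,6,4,1)$ of the Koszul complex has no Noetherian generic ring. The negative statements also hold over $\mathbb Z$; see Remark~\ref{final}.

Our starting point is the work of Guerrieri, Ni and Weyman \cite{GNW1}. They define higher structure maps by successive liftings, record the indeterminacy with defect variables, and check relations on a split exact complex. They then show that a link exchanges these maps, so that a unit in a higher map is brought down to a lower one after some links. We use the same mechanism without linkage or perfection, and in lengths greater than three. Structure maps give canonical first order deformations of any resolution. Differentiating $d_n$ along them produces a chain of ideals $J_0\subseteq J_1\subseteq\cdots$ which commutes with specialization. A Noetherian generic ring would make this chain stop after a uniform number of steps. To see that it does not, we integrate the deformations to families over $\SL_2$. These move the graded Betti numbers by reflections, and the reflections generate an affine Weyl group.

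The closest relatives of this argument are the following. The union of the $J_j$ is modelled on the ideal of structure maps which detects licci ideals in \cite{GNW2}. Our examples of length three play the role of the resolutions attached to Schubert cells in \cite{NW,GNW2}, and for $f_0=1$ our result in length three is what the infinite families of licci ideals in \cite{GNW2,GNW3} suggest. The graphs in \S3.3 are those attached to Gorenstein ideals in \cite{CGNW,GNW3}. We use no results from these papers. For $(1,4,6,4,1)$ we need a structure of a different kind, whose Weyl group is of affine type $F_4$.

In \S2 we reduce to the last few maps of a resolution and set up the structure maps. In \S3 we prove a criterion that excludes Noetherian generic rings and apply it three times. In \S4 we construct the polynomial generic rings, treat two remaining formats, and prove Theorem~\ref{main}. The computations needed for $(1,4,6,4,1)$ are postponed to \S5.

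\section{Preliminaries}

Throughout, $k$ is a field of characteristic zero. Rings are commutative $k$-algebras, not necessarily Noetherian. The grade of a finitely generated ideal is defined by Koszul cohomology, or equivalently by \v Cech cohomology $H^i_I$; the unit ideal has infinite grade. Put $I(d_i)=I_{r_i}(d_i)$. A complex of format $f$ is acyclic if and only if $\grade I(d_i)\geq i$ for all $i$. In that case $d_n,\dots,d_i$ are split away from $V(I(d_i))$. See \cite{BE73}, \cite{No} and \cite[\S9.1]{BH}.

\subsection{Tails of resolutions}

\begin{lem}\label{depth}
Let $\mathbb L:0\to L_p\to\cdots\to L_0$ be a complex of finite free modules which is acyclic away from $V(I)$, where $I$ is finitely generated. Suppose $\grade I\geq p+s$ with $s\geq0$, and put $M=H_0(\mathbb L)$. Then $\mathbb L$ is acyclic, $H^i_I(M)=0$ for $i<s$, and naturally
\[
H^s_I(M)\cong\ker\big(H^{p+s}_I(L_p)\to H^{p+s}_I(L_{p-1})\big).
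\]
\end{lem}

\begin{proof}
Tensor $\mathbb L$ with the \v Cech complex of $I$. The modules $H_j(\mathbb L)$ with $j>0$ are $I$-power torsion. So the total cohomology is $H_j(\mathbb L)$ in degree $-j<0$ and $H_I^i(M)$ in degree $i\geq0$. By the other spectral sequence it vanishes below degree $s$, and in degree $s$ it is the displayed kernel.
\end{proof}

Let $1\leq e<n$, and let $L=R^m$ have basis $l_1,\dots,l_m$. A \emph{tail} of type $(r_e,\dots,r_n;m)$ is a complex
\[
\FF:\ 0\to F_n\to\cdots\to F_e\xrightarrow{d_e}L^*,\qquad \grade I(d_i)\geq i\ \text{ for } i>e,
\]
where $F_i=R^{r_i+r_{i+1}}$. There is no condition on the rank of $d_e$. Put $N=\coker d_{e+1}$. The map $d_e$ amounts to a map $a:L\to N^*$, and we write $a^j=a(l_j)$ for its rows. A \emph{specialization} of $\FF$ is a base change which is again a tail.

The \emph{split locus} is $U=\Spec R\setminus V(I(d_{e+1}))$. Since $e+1\geq2$, we have $R=\Gamma(U,\mathcal O)$. On $U$ the module $N$ is locally free of rank $r_e$, and the bases trivialize its determinant. This gives an alternating form $[\,\cdots]:\W^{r_e}N\to R$, the multiplier of \cite{BE74}. The elements $[u_1,\dots,u_{r_e-1},\,\cdot\,]\in N^*$ are the \emph{trivial syzygies}. They generate $N^*$ on $U$.

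The next lemma is a form of Bruns's method of completing a resolution \cite{Br76}.

\begin{lem}\label{rows}
Let $\FF$ be a tail over a Noetherian ring, with $m\geq r_e+e-1$. Add to each $a^j$ a generic linear combination of the trivial syzygies, with new variables $v$ as coefficients. Then $\grade I_{r_e}(d_e)\geq e$ in $R[v]$.
\end{lem}

\begin{proof}
Let $P\supseteq I_{r_e}(d_e)$ be a prime lying over $\mathfrak p\subset R$. If $\mathfrak p\notin U$, then $\depth R[v]_P\geq\depth R_{\mathfrak p}>e$. If $\mathfrak p\in U$, then in the fibre over $\mathfrak p$ the map $N\to L^*$ is a generic $m\times r_e$ matrix. It drops rank in codimension $m-r_e+1\geq e$. Hence $\depth R[v]_P\geq e$ in both cases.
\end{proof}

We refer to this way of estimating a grade as the \emph{fibrewise argument}.

A \emph{test ring} is a local ring essentially of finite type over $k$. A format, or a type of tail, is \emph{bounded} if one complex of that kind over a Noetherian ring specializes to every complex of that kind over a test ring.

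\begin{lem}\label{reduce}
Let $f$ be a bounded format.
\begin{enumerate}
\item[(a)] Every format with $r_0'=r_0$ and $0\leq r_i'\leq r_i$ for $i\geq1$ is bounded.
\item[(b)] If $f$ is admissible and $m\leq f_{e-1}$, then the type $(r_e,\dots,r_n;m)$ is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\GG$ over $S$ show that $f$ is bounded. For (a) it suffices to lower one $r_i$ by one. Invert the corner entry of $d_i$ in $S$ and cancel it by Gaussian elimination, obtaining $\GG'$. A homomorphism that specializes $\GG$ to $\FF'\oplus(R\xrightarrow{1}R)$ specializes $\GG'$ to $\FF'$.

For (b), take a tail over a test ring $(R,\m)$ and extend $d_e$ by zero to $f_{e-1}$ rows. Apply Lemma~\ref{rows} to it, and then successively to $d_{e-1}=0,\dots,d_1=0$. This gives a resolution of format $f$ over the test ring $R[v]_{(\m,v)}$. Setting $v=0$ recovers the tail. So the corresponding part of $\GG$ specializes to it.
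\end{proof}

\subsection{The generic ring}

We recall the known positive results.

\begin{thm}\label{known}
{\rm(a) (Hochster \cite[Theorem 7.2]{H75})} Each format of length at most two has a generic resolution over a finitely generated ring.

{\rm(b) (Weyman \cite{W18})} Over $\mathbb C$, each format of length three has a generic ring $\hat R_{gen}$. If $r_1,r_3\geq1$, $r_2\geq2$ and $\frac1{r_1+1}+\frac1{r_2-1}+\frac1{r_3+1}>1$, then $\hat R_{gen}$ is Noetherian.
\end{thm}

We also need a graded version of Bruns's ring. Fix a type of tail, and let $\Lambda$ be the free abelian group on the basis vectors of $F_n,\dots,F_e,L^*$. A \emph{shift vector} is a homomorphism $\lambda:\Lambda\to\mathbb Z$. A tail over a $\mathbb Z$-graded ring is \emph{graded with shifts $\lambda$} if its maps have degree zero when the basis vectors are given these degrees.

\begin{lem}\label{bruns}
There is a tail $\FF^{gen}$ over a $\Lambda$-graded ring $T$ with the following property. Every graded tail over $R$ with shifts $\lambda$ is obtained from $\FF^{gen}$ by a homomorphism $T\to R$ that sends $T_\chi$ into $R_{\lambda(\chi)}$ for all $\chi\in\Lambda$.
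\end{lem}

\begin{proof}
Follow \cite{Br84}. Start with generic matrices modulo the equations of a complex. For each $i>e$, consider the Koszul cochain complex on the $r_i$-minors of $d_i$. For each homogeneous cocycle of cohomological degree less than $i$, adjoin homogeneous variables and equations which make it a coboundary; in degree zero this sets it equal to zero. Iterate and take the direct limit $T$. The grade conditions hold in $T$. Over a graded tail all these equations have homogeneous solutions, which define $T\to R$.
\end{proof}

\subsection{Generic structure maps and relations}

Our structure maps come from a \emph{system of lifts}. This is a finite list of linear systems, each with coefficients built from $\FF$ and from the solutions of the previous ones. Each system will be solvable for every tail, and the solutions of its homogeneous part will form the image of an explicit matrix. As in \cite{GNW1}, we add to a particular solution the image of a vector of new \emph{defect variables}. The result is the \emph{generic choice} of lifts, defined over a polynomial ring over $R$. Any choice of lifts for any specialization of $\FF$ is obtained from it by substitution. If $\FF$ is graded, the generic choice can be taken homogeneous.

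Let $\UU$ be the scheme of tails with $I(d_{e+1})=R$, together with a choice of lifts. The split complexes $F_n\to\cdots\to F_e$ form a homogeneous space $\mathcal X$ for $\prod\GL(F_i)$, and $a$ is a point of a vector bundle over $\mathcal X$. In our examples each lift ranges over a torsor under a vector bundle. So $\UU$ is smooth and irreducible. The following extends \cite[Theorem 2.1]{GNW1}.

\begin{lem}\label{split}
A regular function on $\UU$ defines an element of $R$ for every tail with lifts over $R$, compatibly with specialization. Polynomial identities between such functions hold in $R$.
\end{lem}

\begin{proof}
Pull back along $U\to\UU$ and use $R=\Gamma(U,\mathcal O)$.
\end{proof}

\section{Deformations by higher structure maps}

\subsection{A criterion}

A \emph{deformation} of a tail $\FF$ is a tuple of matrices $\theta=(\delta d_n,\dots,\delta d_e)$ such that $\FF+\varepsilon\theta$ is a complex over $R[\varepsilon]/(\varepsilon^2)$. It is \emph{trivial} if it comes from a change of bases $1+\varepsilon X$. It is \emph{elementary} if it only adds $\varepsilon$ times a trivial syzygy to one $a^j$. In the graded case, $\theta$ has degree $t$ if the degree of each of its entries exceeds that of the corresponding entry of $\FF$ by $t$.

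Fix a type, a system of lifts $w$, and finitely many deformations $\theta_i(\FF,w)$ given by regular functions on $\UU$. Let $\Theta(\FF)$ be the module spanned by the trivial deformations, the elementary ones, and the $\theta_i(\FF,w)$ for all choices of $w$. We assume that $\Theta$ is compatible with changes of bases. This holds in our examples, since they are defined by multilinear algebra.

As $k$ is infinite, we may replace the $\theta_i(\FF,w)$ by their coefficients with respect to the defect variables, for the generic choice $w$. Therefore $\Theta(\FF)$ is finitely generated, and its image spans $\Theta(\FF\otimes R')$ for every specialization.

Call a shift vector $\kappa$ \emph{positive} if, for every graded tail with shifts $\kappa$, the entries of $d_n$ have positive degree and $\Theta(\FF)$ is generated by trivial deformations and homogeneous deformations of degree $\geq0$. The second condition holds if the elementary deformations and the $\theta_i$ have degree $\geq0$ and all defect variables have degree $\leq0$.

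We now define ideals $J_j(\FF)\subseteq R$, starting with $J_0(\FF)=I(d_n)$. Choose $\theta_1,\dots,\theta_s$ which generate $\Theta(\FF)$ modulo the trivial deformations. Then $\FF_\theta=\FF+\sum\varepsilon_i\theta_i$ is a tail over $R[\varepsilon_1,\dots,\varepsilon_s]/(\varepsilon)^2$. Let $J_{j+1}(\FF)$ be generated by the coefficients of $1,\varepsilon_1,\dots,\varepsilon_s$ in the elements of $J_j(\FF_\theta)$. Put $J_\infty=\bigcup_jJ_j$.

\begin{lem}\label{ideals}
The ideals $J_j(\FF)$ are finitely generated and increasing. They do not depend on the $\theta_i$ or on the bases, and they commute with specialization. Moreover:
\begin{enumerate}
\item[(a)] If $D$ is a $k$-derivation of $R$ with $D\FF\in\Theta(\FF)$, then $D(J_j)\subseteq J_{j+1}$.
\item[(b)] If $\kappa$ is positive, then $J_j(\FF^{gen})$ is generated by finitely many $\Lambda$-homogeneous elements whose degrees $\chi$ satisfy $\kappa(\chi)>0$.
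\end{enumerate}
\end{lem}

\begin{proof}
Use induction on $j$. Let $\theta'$ be any tuple in $\Theta(\FF)$. Up to a change of bases, $\FF_{\theta'}$ is obtained from $\FF_\theta$ by an $R$-linear substitution of the $\varepsilon_i$. So the coefficients of elements of $J_j(\FF_{\theta'})$ lie in the ideal defined by $\theta$. This proves independence, and the other general assertions follow. For (a), specialize along $r\mapsto r+\varepsilon Dr$ and take $\theta'=D\FF$.

If $\FF$ is graded with shifts $\kappa$, choose the $\theta_i$ homogeneous of degree $\geq0$ and put $\deg\varepsilon_i=-\deg\theta_i$. Then $\FF_\theta$ has shifts $\kappa$, and taking coefficients does not lower degrees. By induction, $J_j(\FF)$ is generated by homogeneous elements of positive degree. Apply this to $T$, graded through $\kappa$. The torus $\Hom(\Lambda,k^*)$ changes $\FF^{gen}$ only by a change of bases, so $J_j(\FF^{gen})$ is $\Lambda$-homogeneous. This gives (b).
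\end{proof}

\begin{lem}\label{flow}
Let $H$ be a connected linear algebraic group. Let $\FF'$ be a tail over $R\otimes k[H]$ which restricts at $1\in H$ to a tail $\FF$ with $J_\infty(\FF)=R$. Suppose that $D\FF'\in\Theta(\FF')$ for right invariant vector fields $D$ generating the Lie algebra of $H$. Then $J_\infty(\FF')$ is the unit ideal.
\end{lem}

\begin{proof}
By Lemma~\ref{ideals}(a), $J_\infty(\FF')$ is stable under the Lie algebra, hence under translation by $H$. It therefore has the form $I\otimes k[H]$. Specializing at $1$ gives $I=R$.
\end{proof}

A \emph{model} is a graded tail $\FF$ with $J_\infty(\FF)=R$, where $R$ is a smooth $\mathbb Z$-graded domain of finite type with a homogeneous ideal $\m$ such that $R/\m=k$. Note that $\m$ contains every homogeneous element of nonzero degree. A model with homogeneous lifts is in \emph{general position} if $U\to\UU$ is smooth.

\begin{lem}\label{general}
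Any model can be replaced by one in general position with the same shifts.
\end{lem}

\begin{proof}
First make a generic change of bases in $F_e,\dots,F_n$. This makes $U\to\mathcal X$ smooth. Next add generic combinations of trivial syzygies to the $a^j$, and finally adjoin the defect variables. Each of the later steps parametrizes the fibres of the next bundle in the construction of $\UU$ by an affine linear surjection. So $U\to\UU$ is smooth. Every step tensors $R$ with some $k[H]$ as in Lemma~\ref{flow}, so $J_\infty$ remains the unit ideal. The grading extends, and we extend $\m$ by the ideal of $1\in H$.
\end{proof}

Consider a reflection $s(\lambda)=\lambda+\alpha(\lambda)v$ of shift vectors, where $\alpha(v)=-2$. We say that $s$ is \emph{realized} if, whenever there is a model with shifts $\lambda$, there is one with shifts $s(\lambda)$. The transposition of two basis vectors of one module is clearly realized.

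To realize other reflections we use $h=(h_{ij})\in\SL_2$. A \emph{doublet} is a pair $(p,\bar p)$ with $\deg\bar p=\deg p+\alpha(\lambda)$. We put
\[
p^h=h_{11}p+h_{12}\bar p,\qquad \bar p^{\,h}=h_{21}p+h_{22}\bar p .
\]
Grade $k[\SL_2]$ by $\deg h_{11}=\alpha(\lambda)=-\deg h_{22}$ and $\deg h_{12}=\deg h_{21}=0$. Then $p^h$ has the degree of $\bar p$, and $\bar p^{\,h}$ has the degree of $p$. The point $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ has a homogeneous ideal. The Lie algebra is generated by right invariant vector fields $\vE,\vF$ with
\[
\vE p^h=\bar p^{\,h},\quad \vE\bar p^{\,h}=0,\qquad \vF p^h=0,\quad \vF\bar p^{\,h}=p^h .
\]

\begin{lem}\label{reflect}
Assume $n\leq e+2$. Let $\FF^h$ be a complex whose entries are regular functions on $\UU\times\SL_2$, with $\FF^1=\FF$. Suppose that:
\begin{enumerate}
\item[(a)] for $e<i\leq n$, the points of $\UU$ over which $d_i^h$ has rank less than $r_i$ for some $h$ form a set of codimension at least $i-1$;
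\item[(b)] $\vE\FF^h$ and $\vF\FF^h$ lie in $\Theta(\FF^h)$ for every model in general position;
\item[(c)] $\FF^h$ is graded with shifts $s(\lambda)$ when $\FF$ has shifts $\lambda$.
\end{enumerate}
Then $s$ is realized.
\end{lem}

\begin{proof}
Take a model in general position. We first check that $\FF^h$ is a tail over the smooth ring $R\otimes k[\SL_2]$, so that (b) makes sense. Let $Z$ be a component of $V(I(d_i^h))$. If its image in $\Spec R$ lies in $V(I(d_i))$, then $Z$ has codimension at least $i$. Otherwise the general fibre of $Z$ misses $h=1$. The image has codimension at least $i-1$, by (a) on $U$ and because the complement of $U$ has codimension at least $e+1\geq i-1$. Again $Z$ has codimension at least $i$. By Lemma~\ref{flow} and (c), $\FF^h$ is a model with shifts $s(\lambda)$.
\end{proof}

Let $1_L$ be the shift vector equal to $1$ on the basis of $L^*$ and to $0$ elsewhere.

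\begin{thm}\label{criterion}
Let $s_i(\lambda)=\lambda+\alpha_i(\lambda)v_i$ be realized reflections such that $(-\alpha_i(v_j))$ is a Cartan matrix of affine type. Let $(n_j)$ be a null vector of this matrix with all $n_j>0$. Suppose that $\sum n_jv_j$ is a nonzero multiple of a positive shift vector $\kappa$. Suppose also that the numbers $\alpha_i(1_L)$ are $\leq0$ and not all zero. Then the type is not bounded.
\end{thm}

\begin{proof}
A split tail over $k$ with $a=0$ is a model with shifts $\lambda=1_L$. Regard the $\alpha_i$ as simple coroots and the $-v_i$ as simple roots. The level of $\lambda$ is a combination of the $\alpha_i(\lambda)$ with positive coefficients, so it is nonzero. Let $w$ be a nontrivial translation in the affine Weyl group. By \cite[(6.5.2)]{Kac},
\[
\lambda_t:=w^t\lambda=\lambda+t\lambda'+ct^2\kappa\qquad\text{with } c\neq0 .
\]
That formula applies here because the coefficients of the $v_i$ in $w^t\lambda-\lambda$ depend only on the Cartan matrix and on the numbers $\alpha_i(\lambda)$. For each $t\geq0$ there is a model $(R_t,\m_t,\FF_t)$ with shifts $\lambda_t$.

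Suppose that $\GG$ over a Noetherian ring shows the type to be bounded. Then $J_j(\GG)=J_\infty(\GG)$ for some $j$. Specializing to $(R_t)_{\m_t}$ gives $J_j(\FF_t)\not\subseteq\m_t$ for all $t$. On the other hand, let $\chi$ be the degree of one of the finitely many generators in Lemma~\ref{ideals}(b). Since $\kappa(\chi)>0$, we have $\lambda_t(\chi)\neq0$ for large $t$. By Lemma~\ref{bruns}, $J_j(\FF_t)\subseteq\m_t$ for large $t$. This is a contradiction.
\end{proof}

In the applications, $\mu_1,\dots,\mu_m$ denote the shifts of $L^*$. We put $\rho_i=\mu_i-\mu_{i+1}$; its reflection is the transposition of $\mu_i$ and $\mu_{i+1}$.

\subsection{Resolutions of length three}

\begin{thm}\label{three}
Let $p,q,t$ be positive integers with $1/p+1/q+1/t=1$. For $n=3$ and $e=2$, the type $(q+1,t-1;p+q)$ is not bounded.
\end{thm}

\begin{proof}
Write $d=d_3$, and let $g_1,\dots,g_{t-1}$ be the basis of $F_3$. By Lemma~\ref{depth}, $N=\Gamma(U,N)$. So there are maps $\Delta:\W^{q+1}L\to R$ and $\bar b:\W^qL\to N$ determined on $U$ by
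\begin{equation}\label{bbar}
(\W^{q+1}a)(\nu')=\Delta(\nu')\,[\,\cdots],\qquad (\W^qa)(\nu)\wedge\phi=\phi(\bar b(\nu))\,[\,\cdots]\quad(\phi\in N^*).
\end{equation}
The only lift we need is a lift $b:\W^qL\to F_2$ of $\bar b$. It is unique up to $d\circ M$ with $M:\W^qL\to F_3$. By Cramer's rule in $N$, there is a unique $c:\W^{q+1}L\to\Hom(F_2,F_3)$ such that
\begin{equation}\label{cramer}
\Delta(\nu')\,\mathrm{id}_{F_2}=d\circ c(\nu')+\sum_{i=1}^{q+1}(-1)^{q+1-i}\,b(u_1\wedge\cdots\widehat{u_i}\cdots\wedge u_{q+1})\otimes a(u_i)
\end{equation}
for $\nu'=u_1\wedge\dots\wedge u_{q+1}$. In particular $c(\nu')\circ d=\Delta(\nu')\,\mathrm{id}$. Hence, for $\nu\in\W^qL$ and $\psi\in F_3^*$, the formulas
\[
\delta d=b(\nu)\otimes\psi,\qquad \delta a(l)=-\psi\circ c(\nu\wedge l)
\]
define a deformation $\theta_{\nu,\psi}$. We use these to define $\Theta$.

Let $\gamma_i=\deg g_i$, and let $\sigma$ be the sum of the shifts of $F_2$. Let $\kappa$ have $\gamma_i=q$, $\mu_j=-t$, and zero shifts on $F_2$. For these shifts the entries of $d$ and $b$ have degree $q$, and those of $a$ have degree $t$. So $M$ and $\theta_{\nu,\psi}$ have degree zero. Trivial syzygies have degree $(t-1)q\geq t$. Thus $\kappa$ is positive.

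Now put $\nu=l_1\wedge\dots\wedge l_q$ and $b_0=b(\nu)$. For $j>q$ put $\Delta_j=\Delta(\nu\wedge l_j)$ and $\bar a^j=g_1^*\circ c(\nu\wedge l_j)$. Take the doublets $(dg_1,b_0)$ and $(a^j,-\bar a^j)$ for $j>q$. Define $\FF^h$ by replacing $dg_1$ and these $a^j$ with their transforms. The corresponding reflection has
\[
\alpha=\sigma-\sum_i\gamma_i-\gamma_1-(\mu_1+\dots+\mu_q),
\]
and $v$ has $\gamma_1=1$, $\mu_j=-1$ for $j>q$, and all other coordinates zero.

Equation \eqref{cramer} for $\nu\wedge l_j$ reads $PQ=\Delta_j\,\mathrm{id}$ with square matrices $P,Q$. The columns of $P$ are those of $d$ followed by $q+1$ values of $\pm b$. The rows of $Q$ are those of $c(\nu\wedge l_j)$ followed by $a^1,\dots,a^q,a^j$. On $\UU$, and in a model in general position, $\Delta_j$ is nonzero, so also $QP=\Delta_j\,\mathrm{id}$. Transforming the doublets leaves $dg_1\otimes\bar a^j+b_0\otimes a^j$ and $\det P$ unchanged. So both matrix identities persist. In particular $\FF^h$ is a complex.

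The map $d^h$ can drop rank only where $\bar b(\nu)=0$, that is, where $a^1,\dots,a^q$ are dependent in the rank $q+1$ bundle $N^*$. This has codimension two, which proves condition (a) of Lemma~\ref{reflect}. Condition (c) holds by construction.

For (b), the identity $QP=\Delta_j\,\mathrm{id}$ gives $\Delta_j\det P=\Delta_j^{q+1}$ for $\FF$. For $\FF^h$, with its own function $\Delta^h_j$, it gives $\Delta_j^h\det P=\Delta_j^{q+1}$. Hence $\Delta_j^h=\Delta_j$. As $\coker d^h$ is torsion free, the last $q+1$ columns of the transformed $P$ lift the corresponding values of $\pm\bar b$ for $\FF^h$. For this choice of lifts, $\vE\FF^h=\theta_{\nu,g_1^*}$. Also $\vF\FF^h=0$. So the reflection is realized.

The forms $\rho_i$, $\alpha$ and $\gamma_i-\gamma_{i+1}$ give the affine diagram $T_{p,q,t}$, with $\alpha$ joined to $\rho_q$, and to $\gamma_1-\gamma_2$ if $t>2$. The vector $\sum n_jv_j$ is killed by all these forms and vanishes on $F_2$, so it is a multiple of $\kappa$. The sum of its $\gamma$-coordinates is nonzero. Finally $\alpha(1_L)=-q$. Theorem~\ref{criterion} applies.
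\end{proof}

\subsection{Syzygies of almost complete intersections}

\begin{thm}\label{aci}
For $(n,m)=(4,5)$ or $(5,3)$, and $e=n-1$, the type $(n,1;m)$ is not bounded.
\end{thm}

\begin{proof}
Put $V=F_{n-1}$, with basis $e_1,\dots,e_{n+1}$, and $x=d_n(1)\in V$. The ideal $(x)$ has grade at least $n$, so its Koszul homology vanishes in degrees $\geq2$. Hence there is a lift $w:\W^2L\to\W^3V^*$ with
\[
w(l\wedge l')(x,\cdot,\cdot)=a(l)\wedge a(l').
\]
It is unique up to contraction with $x$ of a map $\W^2L\to\W^4V^*$. For $l\in L$ and $u,u'\in V$, the formulas
\[
\delta x=a(l)(u)\,u'-a(l)(u')\,u,\qquad \delta a(l')=-w(l\wedge l')(u,u',\cdot)
\]
define a deformation. We use these to define $\Theta$. The trivial syzygies are the Koszul relations on $x$.

Let $\eta$ be the shift of $F_n$, and put $\gamma_i=\deg e_i$. Let $\kappa$ have $\eta=0$, $\gamma_i=-1$ and $\mu_j=-2$. Then $x,a,w$ have entries of degree one, while the defect variables and the deformations have degree zero. So $\kappa$ is positive.

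Write $x=(x',x'')$ and $a^j=(a'^j,a''^j)$, separating the first two coordinates from the others. Put $\bar x=(-a^1_2,a^1_1)$, and for $j\geq2$ put $\bar a^j=w(l_1\wedge l_j)(e_1,e_2,\cdot)$. Then
\[
\det(x',\bar x)+a''^1(x'')=0,\qquad a'^j(x')+a''^j(x'')=0,\qquad a'^j(\bar x)-\bar a^j(x'')=0 .
\]
These equations are preserved if we transform the doublets $(x',\bar x)$ and $(a''^j,-\bar a^j)$, $j\geq2$, and fix the other entries. This defines $\FF^h$, in which $a'^1$ is read off from $\bar x^h$. The reflection has $\alpha=\gamma_1+\gamma_2-\eta-\mu_1$. The vector $v$ has $\gamma_1=\gamma_2=-1$, $\mu_j=-1$ for $j\geq2$, and all other coordinates zero.

If $x^h=0$ then $x''=0$, which has codimension $n-1$ in $\UU$. This proves condition (a) of Lemma~\ref{reflect}. It also shows that $\grade(x'')\geq n-1$ in a model in general position. The deformation $\vF\FF^h$ is elementary. Compare $\vE\FF^h$ with the deformation attached to $(l_1,e_1,e_2)$, for any lift $w$ for $\FF^h$. They have the same $\delta x$, $\delta a^1$ and $\delta a'^j$. So they differ by relations on $x''$, and these are Koszul relations. This proves (b), and (c) holds by construction.

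The forms $\gamma_{i+1}-\gamma_i$, $\alpha$ and $\rho_i$ give the diagram $T_{2,n-1,m+1}$, with $\alpha$ joined to $\gamma_3-\gamma_2$ and to $\rho_1$. This is $T_{2,3,6}$ or $T_{2,4,4}$, so it is affine. As in the previous proof, $\sum n_jv_j$ is a nonzero multiple of $\kappa$. Since $\alpha(1_L)=-1$, Theorem~\ref{criterion} applies.
\end{proof}

\subsection{Free resolutions of format $(1,4,6,4,1)$}

Let $n=4$ and $e=2$, and consider tails of type $(3,3,1;4)$. Put $V=F_3$, with basis $e_1,\dots,e_4$, and $x=d_4(1)$. The wedge product gives nondegenerate symmetric forms $\langle\,,\rangle$ on $\W^2V$ and $\W^2L$. We use them to identify these modules with their duals. Define $\Delta$ and $\bar b:\W^2L\to N$ by \eqref{bbar} with $q=2$. Our lifts are
\[
B:\W^2V\to F_2,\quad y:L\to V,\quad b:\W^2L\to F_2,\quad u:\W^2L\to V,\quad c\in R,\quad B':F_2^*\to V,
\]
subject to the following equations, for all $v\in V$, $l,l'\in L$ and $\phi\in F_2^*$:
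\begin{align}
&B(x\wedge v)=d_3v,\label{L1}\\
&B^*a(l)=x\wedge y(l),\label{L2}\\
&b\text{ lifts }\bar b,\label{L3}\\
&\adj(B)\,b(l\wedge l')=y(l)\wedge y(l')-x\wedge u(l\wedge l'),\label{L4}\\
&c\,\langle B^*\phi,B^*\phi\rangle-2\phi(d_3B'\phi)=\langle b^*\phi,b^*\phi\rangle.\label{L5}
\end{align}
Here $\adj(B)$ is the adjugate of the $6\times6$ matrix $B$. Lemma~\ref{lifts} shows that these lifts exist, and describes their indeterminacy. They give two families of deformations.

\medskip\noindent\textbf{The first family.} By Lemma~\ref{ylemma} there is a map $z:\W^2L\to F_2^*$, regular on $\UU$, with
\[
B^*z(l\wedge l')=y(l)\wedge y(l')+x\wedge u(l\wedge l').
\]
For $l\in L$, the formulas
\begin{equation}\label{first}
\delta x=y(l),\qquad \delta d_3=B(y(l)\wedge\cdot\,),\qquad \delta a(l')=z(l\wedge l')
\end{equation}
define a deformation. Indeed, they preserve \eqref{L1} and \eqref{L2} if we put $\delta B=0$ and $\delta y(l')=u(l\wedge l')$.

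\medskip\noindent\textbf{The second family.} Put $\tilde V=Re_0\oplus V$, oriented by $e_0\wedge\dots\wedge e_4$, and $\tilde x=ce_0+x$. Define $C:F_2^*\to\W^2\tilde V$ and $\tilde B:\W^2\tilde V\to F_2$ by
\[
C\phi=B^*\phi+e_0\wedge B'\phi,\qquad \phi(\tilde B\tau)=\tilde x\wedge\tau\wedge C\phi .
\]
Then $\tilde B(v\wedge e_0)=d_3v$, and \eqref{L5} becomes
\begin{equation}\label{L5bis}
\tilde x\wedge C\phi\wedge C\phi=\langle b^*\phi,b^*\phi\rangle .
\end{equation}
By Lemma~\ref{clemma} there are maps $a_v:L\to F_2^*$, linear in $v\in\tilde V$ and regular on $\UU$, with $a_{e_0}=a$ and $a_v(l)\circ\tilde B(\,\cdot\wedge v)=0$. So each oriented basis $e_0',\dots,e_4'$ of $\tilde V$ gives a complex
\begin{equation}\label{second}
R\xrightarrow{\ \tilde x\ }\tilde V/Re_0'\xrightarrow{\ \tilde B(\cdot\wedge e_0')\ }F_2\xrightarrow{\ a_{e_0'}^*\ }L^* .
\end{equation}
The standard basis gives $\FF$. Moving it by $1+\varepsilon X$ with $X\in\mathfrak{sl}(\tilde V)$ deforms $\FF$. This deformation is trivial if $X$ preserves $Re_0$. Modulo trivial deformations we thus get four generators, with $\delta x=-ce_i$.

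\begin{thm}\label{koszul}
For $n=4$ and $e=2$, the type $(3,3,1;4)$ is not bounded.
\end{thm}

\begin{proof}
Define $\Theta$ by the two families. Let $\eta$ be the shift of $F_4$, put $\gamma_i=\deg e_i$ and $\Gamma=\sum\gamma_i$, and let $\sigma$ be the sum of the shifts of $F_2$. From \eqref{L1}--\eqref{L5} we find
\begin{align*}
\alpha_y&:=\deg y(l_1)-\deg x=\Gamma-3\eta-\mu_1,\\
\alpha_c&:=\deg c-\deg x_1=2\sigma-3\Gamma+3\eta+\gamma_1-\textstyle\sum_j\mu_j .
\end{align*}
We write a vector that vanishes on $F_2$ as $(\eta;\gamma_1,\dots,\gamma_4;\mu_1,\dots,\mu_4)$.

\medskip\noindent\textbf{Step 1: the reflection for $\alpha_y$.} Put $y^j=y(l_j)$ and $u^j=u(l_1\wedge l_j)$. Take the doublets $(x,y^1)$ and $(y^j,u^j)$ for $j=2,3,4$. Define $\FF^h$ by keeping $B$ and $a^1$, replacing $x$ with $x^h$, and putting
\[
d_3^h=B(x^h\wedge\cdot\,),\qquad a^{j,h}=(B^*)^{-1}(x^h\wedge y^{j,h})\quad(j\geq2).
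\]
By Lemma~\ref{ylemma} these are regular, and condition (a) of Lemma~\ref{reflect} holds. The degree of $x$ increases by $\alpha_y$, that of $a^j$ increases by $2\alpha_y$ for $j\geq2$, and those of $B$ and $a^1$ do not change. So (c) holds with
\[
v_y=(2;\,1,1,1,1;\,0,-2,-2,-2).
\]

The expressions $x\wedge y^1$ and $y^1\wedge y^j-x\wedge u^j$ are invariant under $\SL_2$. Hence the transformed data satisfy \eqref{L1} and \eqref{L2}, and they satisfy \eqref{L4} for $l_1\wedge l_j$ with the same $b(l_1\wedge l_j)$. Let $b'$ be a lift \eqref{L3} for $\FF^h$. Comparing the two instances of \eqref{L4} shows that $\det B\cdot(b-b')(l_1\wedge l_j)\in\im d_3^h$. In a model in general position, $\det B\neq0$ and $\coker d^h_3$ is torsion free. So the vectors $b(l_1\wedge l_j)$ are still valid lifts. For these choices, $\vE\FF^h$ is the deformation \eqref{first} with $l=l_1$, and $\vF\FF^h=0$. This proves (b).

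\medskip\noindent\textbf{Step 2: the reflection for $\alpha_c$.} Give $e_0$ the degree that makes $\tilde x$ homogeneous. Then $(e_0,e_1)$ is a doublet for $\alpha_c$. Let $\FF^h$ be the complex \eqref{second} for the basis $e_0^h,e_1^h,e_2,e_3,e_4$. Lemma~\ref{clemma} gives condition (a). It also shows that $\FF^h$ has lifts with the same $\tilde x$, $\tilde B$ and $a_v$, which gives (b). The degrees of $x_1$, of $d_3e_2,d_3e_3,d_3e_4$, and of all the $a^j$ increase by $\alpha_c$. The other degrees do not change. So (c) holds with
\[
v_c=(1;\,0,1,1,1;\,-1,-1,-1,-1).
\]

\medskip\noindent\textbf{Step 3: the Cartan matrix.} Let $v_i$ be the vector of the transposition attached to $\rho_i$, for $i=1,2,3$. The nonzero pairings off the diagonal are
\[
\alpha_c(v_y)=\alpha_y(v_c)=\alpha_y(v_1)=1,\qquad \rho_1(v_y)=2,\qquad \rho_i(v_{i\pm1})=1 .
\]
The diagram is a chain on five nodes with one double edge. All five forms vanish on
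\[
\kappa=v_c+2v_y+3v_1+2v_2+v_3=(5;\,2,3,3,3;\,-4,-4,-4,-4).
\]
So the Cartan matrix is affine. Also $\alpha_y(1_L)=-1$ and $\alpha_c(1_L)=-4$.

\medskip\noindent\textbf{Step 4: $\kappa$ is positive.} For the shifts $\kappa$, the entries of $x$ have degrees $3,2,2,2$. The entries of $a$, $b$ and $c$ have degrees $4$, $2$ and $3$, and trivial syzygies have degree $6$. So the first family has degree $0$, the four generators of the second have degrees $0,1,1,1$, and the elementary deformations have degree $2$. The defect variables listed in Lemma~\ref{lifts} have the following degrees:
\[
\begin{array}{c|ccccc}
\text{lift}&B&y&b&u&B'\\ \hline
\text{degree}&\gamma_i+\gamma_j+\gamma_k-2\eta&0&2-\gamma_i&0&4-\gamma_i-\gamma_j\ \text{ or }\ 4-\eta
\end{array}
\]
All are $\leq0$. The only other indeterminacy is the action on $(\tilde x,C)$ of the automorphisms $v\mapsto v+\xi(v)e_0$ of $\tilde V$, with $\xi\in V^*$. These fix $e_0$ and induce the identity on $\tilde V/Re_0$. They only conjugate $X\in\mathfrak{sl}(\tilde V)$, so they do not change the span of the second family. We may therefore take $\xi=0$ in computing $\Theta$. Thus $\kappa$ is positive, and Theorem~\ref{criterion} applies.
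\end{proof}

\section{Structure maps and Noetherian generic rings}

\subsection{Formats with a polynomial generic ring}

We use exterior and symmetric powers of complexes. In characteristic zero they are direct summands of tensor powers, so they preserve homotopy equivalences.

\begin{lem}\label{alltrivial}
For a tail over a Noetherian ring, the map $\W^{r_e-1}N\to N^*$ given by the trivial syzygies is an isomorphism in each of the following cases:
\begin{enumerate}
\item[(a)] $e=r_e=1$, or $e=r_e=2$;
\item[(b)] $n=4$ and $e=r_3=3$;
\item[(c)] $n=5$, $e=4$ and $(r_4,r_5)=(4,1)$;
\item[(d)] $n=5$, $e=3$ and $(r_3,r_4,r_5)=(3,4,1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $M=\W^{r_e-1}N$. The map is an isomorphism on $U$, and $N^*=\Gamma(U,N^*)$. So it suffices to show that $M$ has depth at least two at each prime $P\notin U$. For $e=1$ we have $M=R$. For $e=2$ we have $M=N$. If $N_P$ has projective dimension $j\geq1$, then $P\supseteq I(d_{j+2})$, and the Auslander--Buchsbaum formula applies.

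In the other cases, $M$ is the zeroth homology of $\W^{r_e-1}(F_n\to\dots\to F_e)$. In (b) this complex has length $2$, and $\grade I(d_4)\geq4$. In (c) it has length $3$, and $\grade I(d_5)\geq5$. Lemma~\ref{depth} settles both.

In (d), away from $V(I(d_5))$ the complex is locally homotopy equivalent to one of length $2$, and $\grade I(d_4)\geq4$. Its term of degree four is $\W^2F_5=0$, so globally it has length $3$, and $\grade I(d_5)\geq5$. Apply Lemma~\ref{depth} first away from $V(I(d_5))$ and then along it.
\end{proof}

\begin{thm}\label{positive}
The formats $(f_0,3,5,t+3,t)$ and $(f_0,3,5,7,5,1)$, with $f_0,t\geq1$, have generic resolutions over polynomial rings in finitely many variables.
\end{thm}

\begin{proof}
Here $r_i=i$ for $1\leq i<n$. Let $d_n$ be a generic matrix; then $\grade I(d_n)=n$. For $e=n-1,\dots,1$, let the rows of $d_e$ be generic linear combinations of the trivial syzygies of $d_{e+1}$. By Lemma~\ref{rows} the result is acyclic.

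Given any resolution of this format over a Noetherian ring, first specialize $d_n$. The trivial syzygies commute with specialization. By Lemma~\ref{alltrivial}, at each later step every row of $d_e$ is a combination of them. So we can specialize the remaining variables one step at a time.
\end{proof}

\subsection{Free resolutions of format $(1,3,5,7,6,2)$}

Lemma~\ref{alltrivial}(d) fails when $r_5=2$, and the failure reproduces the situation of \S3.3.

\begin{thm}\label{five}
For $n=5$ and $e=3$, the type $(3,4,2;1)$ is not bounded.
\end{thm}

\begin{proof}
Consider a tail of this type over a Noetherian ring $R$, and put $J=I_1(d_5)$. The complex $\W^2(F_5\to F_4\to F_3)$ has length four, and its last map $R\to F_4\otimes F_5$ has the entries of $d_5$, up to sign. Locally away from $V(J)$ we can cancel one entry of $d_5$, and we are then in case (d) of Lemma~\ref{alltrivial}. So there the complex is acyclic and $\W^2N=N^*$. Lemma~\ref{depth} now gives a natural surjection
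\begin{equation}\label{xi}
N^*=\Gamma(\Spec R\setminus V(J),\W^2N)\longrightarrow H^1_J(\W^2N)\cong(0:_{H^5_J(R)}J).
\end{equation}
Let $x_1,\dots,x_5\in J$ generate an ideal $I$ of grade at least five. Then $H^5_J(R)=H^0_J(H^5_I(R))$, and $(0:_{H^5_I(R)}I)=R/I$. So the target of \eqref{xi} is naturally $(I:J)/I$.

Suppose that a tail over a Noetherian ring $S$ shows the type to be bounded. Adjoin variables, and let $x_1,\dots,x_5,y_1,y_2,y_3$ be generic linear combinations of the entries of $d_5$. By the fibrewise argument, $I=(x_1,\dots,x_5)$ has grade at least five. Let $x_6\in I:J$ represent the image of $a^1$ under \eqref{xi}, and write
\[
y_jx_6+\sum_{i=1}^5u_{ji}x_i=0\qquad(j=1,2,3).
\]
The element $x_6$ is unique modulo $I$, and the $u_{ji}$ are then unique up to Koszul relations. Make the generic choice of both. We obtain a tail $\GG'$ of type $(5,1;3)$ over a Noetherian ring. We claim that it specializes to every tail of that type over a test ring, which contradicts Theorem~\ref{aci}.

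Let $(x_1,\dots,x_6)$, with syzygies $(u_j,y_j)$, be such a tail over $R$. We may replace it by any tail over a test ring that specializes to it. After the change of basis $x_i\mapsto x_i+v_ix_6$, with new variables $v_i$, we may thus assume that $I=(x_1,\dots,x_5)$ has grade at least five. Put $J=I+(y_1,y_2,y_3)$.

Take a $6\times2$ matrix whose entries are these eight generators and four zeros. Add to each entry a generic combination of the eight generators, and call the result $d_5$. By the fibrewise argument, $\grade I_2(d_5)\geq5$. Choose $d_4$ by Lemma~\ref{rows}, and localize at the maximal ideal of $R$ together with the new variables. By Nakayama's lemma the entries of $d_5$ generate $J$. Since \eqref{xi} is onto, some $a^1\in N^*$ maps to the class of $x_6\in I:J$.

The tail over $S$ specializes to $(d_5,d_4,a^1)$. As \eqref{xi} is natural, the adjoined variables can then be specialized so as to recover all the $x_i$, $y_j$ and $u_{ji}$. This proves the claim.
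\end{proof}

\subsection{Free resolutions of format $(2,4,5,4,1)$}

Here the obstruction is an infinite chain of structure maps which is linear in the initial one.

\begin{thm}\label{module}
For $n=4$ and $e=1$, the type $(2,2,3,1;1)$ is not bounded.
\end{thm}

\begin{proof}
Put $V=F_3$, $x=d_4(1)$ and $N_2=\coker d_3$. Let $[\,,]$ be the alternating form on $N_2$. It identifies $N_2$ with $N_2^*$, by Lemma~\ref{alltrivial}(a). So over a Noetherian ring we can choose $b:F_1^*\to F_2$ with $[b(\phi),\cdot\,]=\phi\circ d_2$. Since $a^1\circ d_2=0$, we can then choose $v\in V$ with $b(a^1)=d_3v$. These lifts are unique up to $\im d_3$ and $Rx$ respectively. As $b$ is a $5\times4$ matrix, we may define $g_0\in V^*$ by $g_0(w)=\det(b\mid d_3w)$. Then $g_0(x)=g_0(v)=0$.

Suppose $g_j(x)=g_j(v)=0$. The Koszul complex on $x$ is acyclic, so $g_j=\omega_j(x,\cdot)$ for some $\omega_j\in\W^2V^*$. Put $g_{j+1}=\omega_j(v,\cdot)$. Then $g_{j+1}(x)=g_{j+1}(v)=0$, and
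\begin{equation}\label{chain}
x_1g_{j+1}-v_1g_j=(e_1^*\wedge\omega_j)(x,v,\cdot).
\end{equation}

Suppose that the type is bounded. Make the generic choice of $b$ and $v$ over the Noetherian ring that shows this, and construct the $g_j$ there. For some $p$, the element $g_p$ is a linear combination of $g_0,\dots,g_{p-1}$. By specialization, the same holds for some such chain for every tail over a test ring and every choice of $b$ and $v$. We construct an example in which this is impossible.

Let $A=k[x_1,\dots,x_4,v_1,\dots,v_4]$ and $V=A^4$. The Buchsbaum--Rim complex
\[
\BB:\ 0\to A^2\to\W^3V^*\to V^*\to A^2
\]
is acyclic. Its outer maps are given by $x$ and $v$, and its middle map is $\vartheta\mapsto\vartheta(x,v,\cdot)$. Let $E=k[x_1,\dots,x_4,\tau]/(\tau^{p+1})$. It is a finite $A$-module through $v_i\mapsto\tau x_i$. Let $M$ be a second syzygy of $E$ over $A$. Then
\[
H_1(\BB\otimes M)\cong H_3(\BB\otimes E)=\{(s,s')\in E^2: sx+s'v=0\}\cong E .
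\]
Let $g'\in V^*\otimes M$ represent $1\in E$. In the trivial extension $A\ltimes M$, the ideal $(x)$ has grade four, because $x$ is a regular sequence on $E$. The ideal $I_2(x,v)$ has grade at least two, because $M$ is a second syzygy.

Adjoin to $A\ltimes M$ the coordinates of generic forms $\vartheta\in\W^3V^*$ and $\zeta_1,\dots,\zeta_4\in\W^2V^*$. Put $g=g'+\vartheta(x,v,\cdot)$. Away from $V(I_2(x,v))$, $g$ is a generic section of a bundle of rank two. So its entries generate an ideal of grade at least two.

Let $d_3$ have the rows $\zeta_1(x,\cdot),\dots,\zeta_4(x,\cdot),g$. Away from $V(x)$ the first four rows are generic sections of a bundle of rank three. In the fibres, $d_3$ therefore drops rank in codimension three where $g\neq0$, and in codimension two where $g=0$. The fibrewise argument gives $\grade I(d_3)\geq3$.

Let $b$ be the inclusion of the first four coordinates of $F_2$, and define $d_2$ by $\phi\circ d_2=[b(\phi),\cdot\,]$. Where $d_3$ is split, $d_2$ has rank two exactly when $g\neq0$. Hence $\grade I(d_2)\geq2$. Finally put $a^1=(\zeta_i(x,v))_i$, so that $b(a^1)=d_3v$. Localize at the ideal generated by $M$ and all the variables. We obtain a tail over a test ring $(R,\m)$, and a choice of $b$ and $v$ with $g_0=g$.

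The module $H=H_1(\BB\otimes R)$ is a localization of a polynomial extension of $E$, and $M$ annihilates it. The class of $g_0$ is $1$, and $x_1$ is a nonzerodivisor on $H$. By \eqref{chain}, the class of $g_j$ is $\tau^j$. But in $H/\m H=k[\tau]/(\tau^{p+1})$, the element $\tau^p$ is not a $k$-linear combination of lower powers. This is a contradiction.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{main}]
Theorems~\ref{known} and \ref{positive} give (3)$\Rightarrow$(1), and (1)$\Rightarrow$(2) is clear. Suppose that $f$ is admissible and is not listed in (3). We claim that $(r_1,\dots,r_n)$ is componentwise at least one of the following sequences, extended by zeros.
\[
\begin{array}{l|l|l}
\text{ranks}&\text{type that is not bounded}&\text{Theorem}\\ \hline
(p-1,q+1,t-1),\ \frac1p+\frac1q+\frac1t=1&(q+1,t-1;p+q)&\ref{three}\\
(2,2,3,1)&(2,2,3,1;1)&\ref{module}\\
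(1,3,3,1)&(3,3,1;4)&\ref{koszul}\\
(1,2,4,1)&(4,1;5)&\ref{aci}\\
(1,2,3,5,1)&(5,1;3)&\ref{aci}\\
(1,2,3,4,2)&(3,4,2;1)&\ref{five}
\end{array}
\]
For $n=3$, this is because every graph $T_{p,q,t}$ that is not Dynkin contains an affine one. For $n\geq4$ with $(r_1,r_2,r_3)\neq(1,2,3)$, use the second, third or fourth row. In the remaining cases $n\geq5$, and either $r_4\geq5$ or $r_5\geq2$. Note here that $n\geq6$ forces $r_5\geq5$. Use the last two rows.

If $f$ were bounded, Lemma~\ref{reduce}(a) and then (b) would make the type in the middle column bounded. So (2) fails.
\end{proof}

\begin{remark}\label{final}
The proof of (2)$\Rightarrow$(3) works over any field of characteristic zero. Taking $k=\mathbb Q$ and inverting the nonzero integers, we see that an admissible format outside the list has no Noetherian generic ring over $\mathbb Z$ either. A finite collection of Noetherian rings cannot suffice, since their product is Noetherian.

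Singular test rings are needed only in Theorem~\ref{module}. Models are smooth, and our reductions only adjoin variables and localize. So if $n=3$ or $r_1=1$, the equivalence in Theorem~\ref{main} remains true with regular local rings in (2). We make no claim about the problem over a field of positive characteristic.
\end{remark}

\section{Computation over a split exact complex}

We keep the notation of \S3.4. Locally on $\UU$, choose splittings
\[
F_2=\im d_3\oplus N,\qquad \W^2V=(x\wedge V)\oplus\W^2(V/x).
\]
With respect to them,
\begin{equation}\label{coords}
B=\begin{pmatrix}1&P\\0&Q\end{pmatrix},\qquad b=\begin{pmatrix}\beta\\ \bar b\end{pmatrix}.
\end{equation}
The entries of the $3\times3$ matrices $P,Q$, of the $3\times6$ matrix $\beta$, and of $a:L\to N^*$ are independent coordinates over $\mathcal X$.

\begin{lem}\label{lifts}
For a suitable ordering of the basis of $\W^2V$, the equations \eqref{L1}--\eqref{L5} can be solved successively for every tail. The solutions are unique up to the following changes.
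\begin{enumerate}
\item[(a)] Add to $B$ a map $M\circ(x\wedge\cdot\,)$, with $M:\W^3V\to F_2$.
\item[(b)] Add to $y$ or to $u$ a map with values in $Rx$, and to $b$ a map that factors through $d_3$.
\item[(c)] Add to $B'\in V\otimes F_2$ an element in the image of $\W^2V\oplus(F_4\otimes F_2)$, under the differential of $S^2(F_4\to V\to F_2)$.
\item[(d)] Act on $(\tilde x,C)$ by $v\mapsto v+\xi(v)e_0$, with $\xi\in V^*$. This adds $\xi(x)$ to $c$.
\end{enumerate}
\end{lem}

\begin{proof}
The Koszul complex on $x$ is acyclic and self-dual. This gives $B$ and its indeterminacy. The element $B^*a(l)$ is orthogonal to $x\wedge V$, so its product with $x$ is zero. This gives $y$. Applying Lemma~\ref{depth} away from $V(x)$, and then along $V(x)$, shows that $N=\Gamma(U,N)$. So $\bar b$ is defined over $R$, and it has a lift $b$.

For $u$ we need the identity
\[
x\wedge\adj(B)\,b(l\wedge l')=x\wedge y(l)\wedge y(l').
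\]
By Lemma~\ref{split}, applied to the first three lifts, it suffices to check this over a field with $B$ invertible and $x\neq0$. Both sides are unaffected by a change of basis of $F_2$, and they are equivariant under $\SL(V)$. So assume that $F_2=\W^2V$, $B=1$ and $x=e_1$. Then $N=\W^2(V/x)$, and $a(l)$ is the image of $y(l)$ in $N^*=V/x$. Hence $\bar b(l\wedge l')=\pm\, y(l)\wedge y(l')$ with a universal sign. We order the basis of $\W^2V$ so that the sign is $+$.

We turn to \eqref{L5}, an equation in $S^2F_2$. The quadrics $\phi(d_3B'\phi)$ form the kernel of $S^2F_2\to S^2N$. Consider the complex
\[
S^2(F_4\to V\to F_2):\quad 0\to R\to V\to\W^2V\oplus F_2\to V\otimes F_2\to S^2F_2 ,
\]
whose first map is given by $x$. Away from $V(x)$ it is locally homotopy equivalent to a complex of length two, and $\grade I(d_3)\geq3$. By Lemma~\ref{depth} it is acyclic there, and there a section of $S^2N$ that vanishes on $U$ is zero. A second application shows that the complex is acyclic and that
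\[
H^0_{(x)}(S^2N)\cong(0:_{H^4_{(x)}(R)}x)\cong R/(x).
\]

The quadric $q(\phi)=\langle B^*\phi,B^*\phi\rangle$ generates this module. To see this, first take $R=k[x]$, $F_2=\W^2V$ and $B=1$. Then $q$ vanishes on the isotropic bundle $N^*=x\wedge V$, so it lies in $H^0_{(x)}(S^2N)\cong k$. It is nonzero because all relations of $S^2N$ have coefficients in $(x)$. The general case follows by base change and naturality, since $B$ gives a map of complexes that is the identity on $F_4$ and $V$.

For $\phi\in N^*$ on $U$, the form $b^*\phi$ is pulled back along $a$ from a module of rank three. So $\langle b^*\phi,b^*\phi\rangle=0$. Hence this quadric lies in $H^0_{(x)}(S^2N)$ and equals $cq$ there, with $c$ unique modulo $(x)$. This solves \eqref{L5}. After a change of type (d), any two solutions have the same $c$. By acyclicity they then differ as in (c).
\end{proof}

On $U$ the map $(c,B')\mapsto cq-2\phi(d_3B'\phi)$ has image $\ker(S^2F_2\to S^2N)$, so it has constant rank. Thus all five lifts range over torsors under vector bundles, as was required in \S2.3.

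\begin{lem}\label{ylemma}
The map $z$ and the rows $a^{j,h}$ of Step 1 are regular on $\UU$ and on $\UU\times\SL_2$ respectively. The family $\FF^h$ of Step 1 satisfies condition (a) of Lemma~\ref{reflect}.
\end{lem}

\begin{proof}
Since $\UU$ is smooth, it suffices to check regularity at a generic point of $\det B=0$. By \eqref{coords}, $\det B=\det Q$ vanishes there to order one. So an element of $\W^2V$ lies in the image of $B^*$ over the local ring as soon as its residue is orthogonal to $\ker B$.

At this point $\bar b(l_1\wedge l_j)\notin\im Q$. Hence $\ker B$ is spanned by
\[
\omega=\adj(B)\,b(l_1\wedge l_j)=y^1\wedge y^j-x\wedge u^j .
\]
The wedge product of $\omega$ with each of $x\wedge y^j$, $\ y^1\wedge y^j+x\wedge u^j$ and $y^1\wedge u^j$ is zero. These three elements are the coefficients of $x^h\wedge y^{j,h}$. This proves that $a^{j,h}$ and $z(l_1\wedge l_j)$ are regular. The other values of $z$ are treated in the same way.

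If $x^h=0$ for some $h$, then $B^*a^1=x\wedge y^1=0$. This means $Q^*a^1=0$, which has codimension three. Away from that locus, $d_3^h$ can drop rank only if $\ker B$ contains a nonzero element of $x^h\wedge V$, and such an element is isotropic. At a generic point of $\det B=0$ the kernel is spanned by $(-P\nu,\nu)$ with $Q\nu=0$. Its square is a nonzero affine linear function of $P$, since $x\wedge V$ pairs perfectly with its complement. So $d_3^h$ drops rank only over a set of codimension at least two.
\end{proof}

\begin{lem}\label{clemma}
There are maps $a_v:L\to F_2^*$, linear in $v\in\tilde V$ and regular on $\UU$, with $a_{e_0}=a$ and $a_v(l)\circ\tilde B(\,\cdot\wedge v)=0$. The family $\FF^h$ of Step 2 satisfies condition (a) of Lemma~\ref{reflect}. For a model in general position, $\tilde x$, $C$ and $b$, written in the new basis, give lifts \eqref{L1}, \eqref{L3} and \eqref{L5} for $\FF^h$, and these produce the same maps $a_v$.
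\end{lem}

\begin{proof}
On $\UU$ let $Y=\tilde V/\tilde x$. It is a bundle of rank four, oriented by $\tilde x\wedge\cdot\,$. The map $\tilde B$ factors through $\W^2Y$, and \eqref{L5bis} says that $\tilde B\tilde B^*=bb^*$.

Define $f\in L$ by $\Delta(\tau\wedge l)=\tau\wedge l\wedge f$ for $\tau\in\W^2L$. Then $a(l)(b\tau)=\tau\wedge l\wedge f$. Away from a set of codimension two, $a:L\to N^*$ is onto. There $f$ is unimodular, and $\bar b$ induces an isomorphism $\W^2L/(L\wedge f)\to N$. So $\det b$ is a unit times the determinant of the generic $3\times3$ matrix $\beta|_{L\wedge f}$. In particular $\det b$ is nonzero and vanishes to order at most one along each divisor.

\medskip\noindent\textbf{Construction.} Over the function field, $b^{-1}\tilde B:\W^2Y\to\W^2L$ is an isometry. It carries $Y\wedge e_0$ to $b^{-1}(\im d_3)=L\wedge f$. An isometry of Klein quadrics that respects the two families of planes comes from a projective transformation. So there are a unique isomorphism $\Phi:Y\to L$ and a scalar $\rho$ with
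\[
\Phi(e_0)=f,\qquad b\circ\W^2\Phi=\rho\,\tilde B .
\]
Comparing the quadratic forms gives $\det\Phi=\rho^2$. Define $a_v$ by
\[
a_v(l)(b\tau)=\tau\wedge l\wedge\Phi(v).
\]
Then $a_{e_0}=a$, and $a_v(l)$ kills $\tilde B(Y\wedge v)\subseteq b(L\wedge\Phi(v))$.

\medskip\noindent\textbf{Regularity.} Work over the local ring of a divisor of $\UU$. The composite
\[
Y/e_0\xrightarrow{\ \Phi\ }L/f\cong L\wedge f\xrightarrow{\ b\ }\im d_3\cong Y/e_0
\]
is multiplication by $\rho$. Taking determinants shows that $\rho^2\det b$ and $\rho^3$ differ by a unit. So $\rho$ is a unit times $\det b$, and $\W^2\Phi$ is a unit times $\adj(b)\tilde B$.

If $\det b$ is a unit, then $\W^2\Phi$ is invertible over the local ring. Hence so is $\Phi$, and $a_v$ is regular.

Suppose that $\det b$ is a uniformizer. Let $s_1\leq\dots\leq s_4$ be the valuations of the elementary divisors of $\Phi$. Their sum is $2$. The map $\W^2\Phi$ is regular and its residue has rank at most one, so $s_1+s_2\geq0$ and $s_1+s_3\geq1$. This forces $(s_i)=(0,0,1,1)$. Thus $\Phi$ is regular, and its residue has a two-dimensional image $K$. Since $b\circ\W^2\Phi=\rho\tilde B$, the kernel of the residue of $b$ is $\W^2K$. The form $\tau\mapsto\tau\wedge l\wedge\Phi(v)$ vanishes on $\W^2K$. So it lies in the image of $b^*$, and $a_v$ is regular.

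\medskip\noindent\textbf{Condition (a).} If $x^h=0$, then $x_2=x_3=x_4=0$. This has codimension three. Away from that locus, $d_3^h$ drops rank only if $\ker\tilde B$ meets $Y\wedge e_0^h$ nontrivially. As $\det\tilde B=\pm\det b$, it suffices to consider a generic point of $\det b=0$. There $b$ and $\tilde B$ have rank five.

Let $\phi$ span $\ker b^*$. The intersection $\im b\cap\im d_3=\beta(L\wedge f)$ is a general plane in $\im d_3$, so $\phi(d_3e_1)\neq0$. Put $\omega=\tilde B^*\phi$. Then
\[
\tilde B\omega=bb^*\phi=0,\qquad \omega\wedge e_1\wedge e_0=\phi(d_3e_1)\neq0 .
\]
So $\omega$ spans $\ker\tilde B$. It does not lie in $Y\wedge e_0^h$, whose elements are all killed by $e_1\wedge e_0$.

\medskip\noindent\textbf{The lifts for $\FF^h$.} Equation \eqref{L5bis} does not depend on the oriented basis of $\tilde V$. Neither does the computation that identifies $\tilde B(\,\cdot\wedge e_0)$ with $B(x\wedge\cdot\,)$. So only \eqref{L3} and the assertion about $a_v$ remain. As $\coker d_3^h$ is torsion free, we may work over the fraction field of $R\otimes k[\SL_2]$.

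Choose $\sigma\in\SL(Y)$ with $\sigma e_0=e_0^h$, and put
\[
\sigma_L=\Phi\sigma\Phi^{-1}\in\SL(L),\qquad \sigma_F=b\,(\W^2\sigma_L)\,b^{-1}\in\SL(F_2).
\]
These automorphisms preserve $\Phi$, $b$, $\tilde B$ and the orientations. They carry
\[
Y/e_0\to F_2\xrightarrow{\ a^*\ }L^*\qquad\text{to}\qquad Y/e_0^h\to F_2\xrightarrow{\ a_{e_0^h}^*\ }L^* .
\]
The maps $\bar b$ and $\Delta$ depend only on this oriented sequence. Hence $b$ lifts $\bar b$ for $\FF^h$ as well, and the vector $f$ of $\FF^h$ is $\sigma_Lf=\Phi(e_0^h)$. By the uniqueness of $\Phi$, the tail $\FF^h$ has the same $\Phi$, and therefore the same $a_v$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Br76} W. Bruns, \emph{``Jede'' endliche freie Aufl\"osung ist freie Aufl\"osung eines von drei Elementen erzeugten Ideals}, J. Algebra 39 (1976), 429--439.

\bibitem{Br84} W. Bruns, \emph{The existence of generic free resolutions and related objects}, Math. Scand. 55 (1984), 33--46.

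\bibitem{BH} W. Bruns, J. Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.

\bibitem{BE73} D. Buchsbaum, D. Eisenbud, \emph{What makes a complex exact?}, J. Algebra 25 (1973), 259--268.

\bibitem{BE74} D. Buchsbaum, D. Eisenbud, \emph{Some structure theorems for finite free resolutions}, Adv. Math. 12 (1974), 84--139.

\bibitem{CGNW} T. Chmiel, L. Guerrieri, X. Ni, J. Weyman, \emph{Structure theorems for Gorenstein ideals of codimension four with small number of generators}, arXiv:2503.08813.

\bibitem{EG} E. G. Evans, P. Griffith, \emph{The syzygy problem}, Ann. of Math. 114 (1981), 323--333.

\bibitem{GNW1} L. Guerrieri, X. Ni, J. Weyman, \emph{Higher structure maps for free resolutions of length 3 and linkage}, arXiv preprint, August 2022.

\bibitem{GNW2} L. Guerrieri, X. Ni, J. Weyman, \emph{The linkage class of a grade three complete intersection}, arXiv:2412.00399.

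\bibitem{GNW3} L. Guerrieri, X. Ni, J. Weyman, \emph{Generic models of licci ideals parametrized by Schur functors}, arXiv:2506.09598.

\bibitem{H75} M. Hochster, \emph{Topics in the homological theory of modules over commutative rings}, CBMS Regional Conference Series 24, Amer. Math. Soc., 1975.

\bibitem{Kac} V. Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem{LW} K.-H. Lee, J. Weyman, \emph{Some branching formulas for Kac--Moody Lie algebras}, arXiv:1804.10251.

\bibitem{NW} X. Ni, J. Weyman, \emph{Free resolutions constructed from bigradings on Lie algebras}, arXiv:2304.01381.

\bibitem{No} D. G. Northcott, \emph{Finite free resolutions}, Cambridge University Press, 1976.

\bibitem{W89} J. Weyman, \emph{On the structure of free resolutions of length 3}, J. Algebra 126 (1989), 1--33.

\bibitem{W18} J. Weyman, \emph{Generic free resolutions and root systems}, Ann. Inst. Fourier 68 (2018), 1241--1296.

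\end{thebibliography}

\end{document}
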